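\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\1}{\mathbf 1}
\newcommand{\0}{\mathbf 0}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\hh}{\mathsf h}
\newcommand{\vv}{\mathsf v}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\SDP}{\mathsf{SDP}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Sparsest Cut gap by averaging the gradient]{The $\sqrt{\log n}$ integrality gap for Sparsest Cut can be proved by averaging the gradient}
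\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of the theorem of Naor and Young that the Goemans--Linial semidefinite relaxation of Sparsest Cut has integrality gap $\Omega(\sqrt{\log n})$ on $n$ vertices. As in their work, the gap comes from the vertical-versus-horizontal isoperimetric inequality on the $5$-dimensional Heisenberg group. We prove this inequality in full, and with it the sharp lower bound on the $L_1$ distortion of Heisenberg balls.

The original proof builds a corona decomposition of the boundary of a set. We instead average the horizontal gradient at increasing scales and record the loss in Jensen's inequality at each step. These losses telescope, and their square roots control the vertical perimeter. The argument needs no decomposition of the set, no intrinsic Lipschitz graphs, no classification of monotone sets and no $L_2$ theory.
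\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$. An instance of the \emph{Sparsest Cut Problem} is a set $\cV$ of $n$ vertices together with symmetric nonnegative matrices $C=(C_{xy})$ and $D=(D_{xy})$ indexed by $\cV$, the capacities and the demands. One wishes to estimate
\[
\OPT(C,D)=\min_{A\subseteq\cV}\frac{\sum_{x\in A,\,y\notin A}C_{xy}}{\sum_{x\in A,\,y\notin A}D_{xy}},
\]
where cuts that separate no demand are disregarded.

Linear programming approximates this quantity within a factor\footnote{We write $a\lesssim b$, or $b\gtrsim a$, when $a$ is at most a universal constant times $b$, and $a\asymp b$ when both $a\lesssim b$ and $b\lesssim a$.} $O(\log n)$~\cite{LR99,LLR95,AR98}. Goemans and Linial~\cite{Goe97,Lin02} proposed a stronger, semidefinite relaxation, whose integrality gap we denote by $\rho_\GL(n)$. Khot and Vishnoi~\cite{KV15} showed that $\rho_\GL(n)$ is unbounded, and Cheeger, Kleiner and Naor~\cite{CKN11} that it grows at least like a power of $\log n$. In the other direction, Chang, Naor and Ren~\cite{CNR25}, improving on~\cite{ALN08}, proved $\rho_\GL(n)\lesssim\sqrt{\log n}$. The matching lower bound is due to Naor and Young.

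\begin{thm}[\cite{NY17,NY18}]\label{thm:gap}
For every $n\ge 2$ we have $\rho_\GL(n)\gtrsim\sqrt{\log n}$.
\end{thm}

This paper gives a new proof of Theorem~\ref{thm:gap}. We use the same metric space as Naor and Young and pass through the same isoperimetric inequality, Theorem~\ref{thm:iso} below. What is new is the proof of that inequality, which occupies most of~\cite{NY18} and is reduced here to three elementary lemmas. Only textbook facts are used without proof. Section~\ref{sec:history} records where the ingredients come from.

\subsection{The semidefinite program}
A semimetric $\varrho$ on $\cV$ has \emph{negative type} if $\varrho(x,y)=|v_x-v_y|^2$ for some vectors $v_x$ in a Hilbert space. The Goemans--Linial relaxation is
\[
\SDP(C,D)=\inf_\varrho\frac{\sum_{x,y}C_{xy}\varrho(x,y)}{\sum_{x,y}D_{xy}\varrho(x,y)},
\]
the infimum being over semimetrics of negative type that make the denominator positive. Restricting it to the \emph{cut semimetrics} $|\1_A(x)-\1_A(y)|$ gives $\OPT(C,D)$. The integrality gap $\rho_\GL(n)$ is the supremum of $\OPT(C,D)/\SDP(C,D)$ over instances with $n$ vertices. It is at least $1$, and it is nondecreasing in $n$ because isolated vertices affect neither quantity.

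\subsection{A metric of negative type}
Write vectors of $\R^4$ as $p=(x_1,x_2,y_1,y_2)$, let $\cU=\{X_1,X_2,Y_1,Y_2\}$ be the standard basis, and put $\omega(p,p')=x_1y_1'-y_1x_1'+x_2y_2'-y_2x_2'$. The $5$-dimensional Heisenberg group is $\HH=\R^4\times\R$ with the product
\[
(p,z)(p',z')=\big(p+p',\,z+z'+\tfrac12\omega(p,p')\big).
\]
Its identity is $\0=(0,0)$. For $v\in\R^4$ and $a,t\in\R$ we write $v^a=(av,0)$ and $Z^t=(0,t)$. The elements $Z^t$ are central, and
\begin{equation}\label{eq:comm}
gh=hgZ^{\omega(p,p')}\qquad\text{for } g=(p,z),\ h=(p',z').
\end{equation}
In particular, the commutator of $X_1^a$ and $Y_1^b$ is $Z^{ab}$. Lebesgue measure, denoted $|\cdot|$, is invariant under left and right translations. The dilations $\delta_r(p,z)=(rp,r^2z)$ are automorphisms and multiply it by $r^6$.

Define
\[
\zeta(p,z)=|p|^2+4\ii z,\qquad N(h)=\re\sqrt{\zeta(h)},\qquad d(g,h)=N(g^{-1}h).
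\]
Then $N(p,z)\asymp|p|+\sqrt{|z|}$, $N(h^{-1})=N(h)$, $N(\delta_rh)=rN(h)$, $N(v^a)=|av|$ and $N(Z^t)=\sqrt{2|t|}$. We write $B_r=\{h:N(h)\le r\}$. The following lemma is due to Lee and Naor; we include a proof for completeness.

\begin{lem}[\cite{LN06}]\label{lem:neg}
The function $d$ is a metric of negative type on $\HH$.
\end{lem}

\begin{proof}
Let $(p|p')=\langle p,p'\rangle+\ii\omega(p,p')$, the standard Hermitian product of $\mathbb C^2\cong\R^4$. For $g=(p,z)$ and $h=(p',z')$ we have
\begin{equation}\label{eq:zeta}
\zeta(gh)=\zeta(g)+\zeta(h)+2(p|p').
\end{equation}
Suppose that $g,h\ne\0$. Denote the square roots of $\zeta(g),\zeta(h),\zeta(gh)$ by $a+\ii b$, $a'+\ii b'$, $a''+\ii b''$, and let $(p|p')=u+\ii v$. Since $|p|\le a$ and $|p'|\le a'$, we have $u^2+v^2\le(aa')^2$, whence $v^2\le2aa'(aa'-u)$. The imaginary part of~\eqref{eq:zeta} and Cauchy--Schwarz give
\[
(a''b'')^2=(ab+a'b'+v)^2\le(a+a')^2\Big(b^2+b'^2+\frac{v^2}{2aa'}\Big).
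\]
If $a''>a+a'$, it follows that $b''^2\le b^2+b'^2+aa'-u$. The real part of~\eqref{eq:zeta} then gives $a''^2\le a^2+a'^2+aa'+u\le(a+a')^2$, a contradiction. Thus $N(gh)\le N(g)+N(h)$.

By~\eqref{eq:zeta}, the kernel $e^{-t\zeta(g^{-1}h)}=\overline{e^{-t\zeta(g)}}\,e^{-t\zeta(h)}e^{2t(p|p')}$ is positive semidefinite for $t>0$. Since $\sqrt\zeta=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{-t\zeta})t^{-3/2}\ud t$ when $\re\zeta\ge0$, we get $\sum_{j,k}c_jc_kd(g_j,g_k)\le0$ for all real $c_j$ with sum zero. This is Schoenberg's criterion~\cite{Sch38} for $d$ to be a squared Hilbertian distance.
\end{proof}

\subsection{Embeddings into $L_1$}
For $p\in\Z^4$ and $q\in\Z$ put $[p;q]=\big(p,\,q-\frac12(x_1y_1+x_2y_2)\big)$. Then
\[
[p;q][p';q']=[p+p';\,q+q'+x_1y_1'+x_2y_2'],
\]
so these elements form a subgroup $\HH_\Z$, the discrete Heisenberg group. Its Cayley graph has the edges $\{x,xU\}$, where $x\in\HH_\Z$ and $U\in\cU$. Let $d_W$ be the path metric of this graph and $\cB_R$ its closed ball of radius $R$ about $\0$. Lemma~\ref{lem:neg} gives $d\le d_W$. We write $c_1(\cdot)$ for the least bi-Lipschitz distortion of an embedding into $L_1$.

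\begin{thm}[\cite{NY17,NY18}]\label{thm:embed}
Let $R\ge2$ be an integer and let $\eta:[1,\infty)\to[0,\infty)$ be nondecreasing. If $\phi:\cB_{10R}\to L_1$ satisfies $\eta(d_W(x,y))\le\|\phi(x)-\phi(y)\|_1\le d_W(x,y)$ for all distinct $x,y$, then
\[
\int_1^R\frac{\eta(s)^2}{s^3}\ud s\lesssim1.
\]
In particular, $c_1(\cB_R,d_W)\gtrsim\sqrt{\log R}$.
\end{thm}

Both assertions are sharp, by earlier embeddings of Tessera~\cite{Tes08}.

\subsection{The isoperimetric inequality}

\begin{defn}
For $\Omega\subseteq\HH_\Z$, let $|\partial_\hh\Omega|$ be the number of edges of the Cayley graph that have exactly one endpoint in $\Omega$. For $t\in\N$, let $|\partial_\vv^t\Omega|$ be the number of $x\in\HH_\Z$ such that exactly one of $x$ and $xZ^t$ lies in $\Omega$.
\end{defn}

The next inequality was conjectured in~\cite{LN14} and is the heart of the work of Naor and Young.

\begin{thm}[\cite{NY17,NY18}]\label{thm:iso}
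For every $\Omega\subseteq\HH_\Z$,
\[
\bigg(\sum_{t=1}^\infty\frac{|\partial_\vv^t\Omega|^2}{t^2}\bigg)^{1/2}\lesssim|\partial_\hh\Omega|.
\]
\end{thm}

We first deduce the other two theorems from it.

\subsection{From isoperimetry to the integrality gap}
Fix an integer $R\ge2$ and let
\[
\cV=\{[p;q]\in\HH_\Z:\|p\|_\infty\le R,\ |q|\le R^2\},\qquad\cV_t=\{x\in\cV:xZ^t\in\cV\}.
\]
Then $|\cV|\asymp|\cV_t|\asymp R^6$ for $1\le t\le R^2$. We have $[p;q]=Y_1^{y_1}Y_2^{y_2}X_1^{x_1}X_2^{x_2}Z^q$, and dividing $q$ by $R$ writes $Z^q$ as a product of two commutators of total length at most $6R$. Hence $\cV\subseteq\cB_{10R}$. An edge can leave $\cV$ only from a vertex with $\|p\|_\infty=R$ or $|q|>R^2-R$, so $O(R^5)$ edges do so.

Collapse $\HH_\Z\setminus\cV$ onto the vertex $\0$. For distinct $x,y\in\cV$, let $C_{xy}$ be the number of edges between $x$ and $y$ in the resulting multigraph, and let $C_{xx}=0$. Every semimetric $\varrho\le d_W$ on $\cV$ satisfies
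\begin{equation}\label{eq:cost}
\sum_{x,y}C_{xy}\varrho(x,y)\lesssim R^6+R^5\cdot R\lesssim R^6.
\end{equation}
If $A\subseteq\cV\setminus\{\0\}$, then the capacity of the cut $A$ is exactly $|\partial_\hh A|$. Every cut has a side that avoids $\0$, so by Theorem~\ref{thm:iso} every cut semimetric $\varrho$ on $\cV$ satisfies
\begin{equation}\label{eq:poincare}
\Bigg(\sum_{t=1}^{R^2}\frac1{t^2}\bigg(\sum_{x\in\cV_t}\varrho(x,xZ^t)\bigg)^2\Bigg)^{1/2}\lesssim\sum_{x,y}C_{xy}\varrho(x,y).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $D_{xy}=t^{-3/2}$ if $y=xZ^{\pm t}$ with $1\le t\le R^2$, and $D_{xy}=0$ otherwise. By Cauchy--Schwarz and~\eqref{eq:poincare}, every cut semimetric satisfies
\[
\sum_{x,y}D_{xy}\varrho(x,y)\lesssim\sqrt{\log R}\,\sum_{x,y}C_{xy}\varrho(x,y).
\]
Thus $\OPT(C,D)\gtrsim1/\sqrt{\log R}$. On the other hand, $d$ is feasible for the relaxation, it obeys~\eqref{eq:cost}, and
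\[
\sum_{x,y}D_{xy}d(x,y)=2\sum_{t=1}^{R^2}|\cV_t|\frac{\sqrt{2t}}{t^{3/2}}\asymp R^6\log R.
\]
Thus $\SDP(C,D)\lesssim1/\log R$, and $\rho_\GL(|\cV|)\gtrsim\sqrt{\log R}$. Since $|\cV|\asymp R^6$ and $\rho_\GL$ is nondecreasing and at least $1$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
On $\cV$, the semimetric $\varrho(x,y)=\|\phi(x)-\phi(y)\|_1$ is a nonnegative combination of cut semimetrics~\cite[Chapter~4]{DL97}. By the triangle inequality in $\ell_2$, it therefore satisfies~\eqref{eq:poincare}. Using~\eqref{eq:cost} and $d_W(x,xZ^t)\ge\sqrt{2t}$, we get $\sum_{t\le R^2}\eta(\sqrt{2t})^2/t^2\lesssim1$. The $t$th term is at least $\int_{\sqrt t}^{\sqrt{t+1}}\eta(s)^2s^{-3}\ud s$, which proves the first assertion. The second is the case of linear $\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:iso}}
We work in the continuous group. For $U\in\cU$, let $W_U\subset\HH$ be the subgroup on which the $U$-coordinate vanishes. The map $(w,a)\mapsto wU^a$ is a measure-preserving bijection from $W_U\times\R$ to $\HH$. We call $\{wU^a:a\in\R\}$ a \emph{$U$-line}, and we measure sets of $U$-lines by Lebesgue measure on $W_U$. For measurable $E\subseteq\HH$, let $J_U(w)$ be the essential variation of $a\mapsto\1_E(wU^a)$, that is, its number of jumps after the best modification on a null set. Put
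\[
\Per(E)=\sum_{U\in\cU}\int_{W_U}J_U(w)\ud w .
\]

\begin{thm}\label{thm:cont}
Every measurable $E\subseteq\HH$ satisfies $\displaystyle\int_0^\infty|E\,\triangle\,EZ^t|^2\,\frac{\mathrm dt}{t^2}\lesssim\Per(E)^2$.
\end{thm}

A $U$-line that meets $gB_r$ has length at least $r$ inside $gB_{2r}$, so the set of such lines has measure $O(r^5)$. A covering argument then bounds $\Per(E)$ by a constant times the $5$-dimensional Hausdorff measure of $\partial E$ in the metric $d$. So Theorem~\ref{thm:cont} also contains the continuous inequality of~\cite{NY17}, although we do not need this.

\begin{proof}[Proof of Theorem~\ref{thm:iso} from Theorem~\ref{thm:cont}]
The tiles $x[0,1)^5$, for $x\in\HH_\Z$, are convex sets of volume $1$ that partition $\HH$. Let $E$ be the union of the tiles with $x\in\Omega$. If the closures of two tiles meet, then their labels are at bounded word distance. Hence only $O(|\partial_\hh\Omega|)$ tiles of $E$ touch a tile outside $E$. Each jump on a $U$-line is an endpoint of the segment in which the line meets one of these tiles, and the lines that meet a given tile have measure $O(1)$. Thus $\Per(E)\lesssim|\partial_\hh\Omega|$.

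For $t\in\N$ and $0\le s\le\frac12$, right multiplication by $Z^{t+s}$ moves at least half of the tile labelled $x$ into the tile labelled $xZ^t$. Hence $|E\,\triangle\,EZ^{t+s}|\ge\frac12|\partial_\vv^t\Omega|$. Now apply Theorem~\ref{thm:cont}.
\end{proof}

For smooth $f:\HH\to\R$ and $v\in\R^4$, let $\nabla_vf(x)=\frac{\mathrm d}{\mathrm da}f(xv^a)|_{a=0}$. This is linear in $v$, so $\nabla_vf=\langle v,\nabla f\rangle$ for a vector field $\nabla f:\HH\to\R^4$, the \emph{horizontal gradient}.

The idea of the proof is as follows. If we average $\nabla f$ over larger and larger balls, its $L_1$ norm decreases, and the total decrease is at most $\|\nabla f\|_1$. At a scale where the decrease is small, the field has a nearly constant direction $\nu$ on a typical ball. Its component orthogonal to $\nu$ is controlled by the square root of the decrease. The space $\nu^\perp$ contains two vectors whose commutator is $Z$, so this component controls the vertical increments of $f$, once they are averaged along a segment transverse to $\nu^\perp$. Finally, for an indicator function such averaging causes little cancellation.

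Accordingly, for locally integrable $f$, $U\in\cU$ and $r>0$, we define
\begin{align*}
T_r^Uf(x)&=\int_0^1\big(f(xU^{ra}Z^{r^2})-f(xU^{ra})\big)e^{\ii\pi a}\ud a,\\
\beta_r(f)&=\frac1r\int_\HH\bigg(\min_{U\in\cU}\fint_{gB_{2r}}|T_r^Uf(x)|\ud x\bigg)\ud g,
\end{align*}
where $\fint$ denotes an average. The minimum allows the transverse direction to vary from ball to ball.

\begin{prop}\label{prop:main}
There is a universal constant $\lambda\ge2$ such that every smooth $f:\HH\to\R$ satisfies
\[
\sum_{k=0}^\infty\beta_{\lambda^k}(f)^2\lesssim\|\nabla f\|_1^2.
\]
\end{prop}

Section~\ref{sec:lines} deduces Theorem~\ref{thm:cont} from this proposition, which is then proved in Sections~\ref{sec:kernel} and~\ref{sec:jensen}.

\subsubsection{Monotonicity along lines}\label{sec:lines}
Suppose that $\Per(E)<\infty$, so that almost every $U$-line has finitely many jumps. Call the interval between two consecutive jumps a \emph{gap}, and let $\mathcal I_U(w)$ be the set of gaps of $a\mapsto\1_E(wU^a)$. Put
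\[
\mathsf v(r)=\frac{|E\,\triangle\,EZ^{r^2}|}r,\qquad\gamma_r=\sum_{U\in\cU}\int_{W_U}\sum_{I\in\mathcal I_U(w),\ |I|\le r}\frac{|I|}r\ud w.
\]

\begin{lem}\label{lem:lines}
For every $r>0$ we have $\mathsf v(r)\lesssim\beta_r(\1_E)+\gamma_r$.
\end{lem}

\begin{proof}
We claim that any two monotone functions $u_0,u_1:[0,1]\to\{0,1\}$ satisfy
\begin{equation}\label{eq:mono}
\int_0^1|u_1-u_0|\le\frac\pi2\bigg|\int_0^1(u_1(a)-u_0(a))e^{\ii\pi a}\ud a\bigg|.
\end{equation}
Up to a sign and a null set, $u_1-u_0$ is either $\1_{[s,t]}$ or $\1_{[0,s]}-\1_{[t,1]}$, with $s\le t$. The integral on the right is then that of $e^{\ii\pi a}$ over $[s,t]$ or over $[t-1,s]$, respectively. In both cases the interval has length $\ell=\int_0^1|u_1-u_0|\le1$, so the integral has modulus $\frac2\pi\sin\frac{\pi\ell}2\ge\frac2\pi\ell$. This proves~\eqref{eq:mono}.

For $x=wU^b$, let $\varepsilon_U(x)$ be $1/r$ times the total length of the gaps $I\in\mathcal I_U(w)$ contained in $[b,b+r]$. A gap $I$ is counted for a set of $b$ of length $(r-|I|)_+$, so $\sum_U\|\varepsilon_U\|_1\le r\gamma_r$. The function $a\mapsto\1_E(xU^{ra})$ on $[0,1]$ can be made monotone by changing it between its first and last jumps, which is a set of length $\varepsilon_U(x)$. Do this at both $x$ and $xZ^{r^2}$, and apply~\eqref{eq:mono}. Writing $\Delta(x)=|\1_E(xZ^{r^2})-\1_E(x)|$, we obtain for almost every $x$
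\[
\int_0^1\Delta(xU^{ra})\ud a\lesssim|T_r^U\1_E(x)|+\varepsilon_U(x)+\varepsilon_U(xZ^{r^2}).
\]
Average over $x\in gB_{2r}$. Since $gB_{2r}U^{ra}\supseteq gB_r$ for $a\in[0,1]$, and since $U$ is arbitrary,
\[
\fint_{gB_r}\Delta\lesssim\min_{U\in\cU}\fint_{gB_{2r}}|T_r^U\1_E|+\sum_{U\in\cU}\fint_{gB_{2r}}\big(\varepsilon_U(x)+\varepsilon_U(xZ^{r^2})\big)\ud x.
\]
Integrate over $g\in\HH$ and divide by $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont} from Proposition~\ref{prop:main}]
We may assume that $\Per(E)<\infty$. Each gap contributes a geometric series of sum at most $2$ to $\sum_k\gamma_{\lambda^k}$, so $\sum_{k\ge0}\gamma_{\lambda^k}\le2\Per(E)$.

Let $f_m(x)=\int\tau_m(h)\1_E(hx)\ud h$, where $(\tau_m)$ is a smooth, nonnegative, compactly supported approximate identity. The functions $f_m$ are smooth and converge to $\1_E$ locally in $L_1$. Left and right translations commute, so
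\[
\|f_m(\cdot\,U^b)-f_m\|_1\le\|\1_E(\cdot\,U^b)-\1_E\|_1\le|b|\int_{W_U}J_U .
\]
Hence $\|\nabla f_m\|_1\le\Per(E)$. Proposition~\ref{prop:main} and Fatou's lemma give $\sum_{k\ge0}\beta_{\lambda^k}(\1_E)^2\lesssim\Per(E)^2$. By Lemma~\ref{lem:lines}, we conclude that $\sum_{k\ge0}\mathsf v(\lambda^k)^2\lesssim\Per(E)^2$.

Replacing $E$ by $\delta_{1/s}E$ turns $\mathsf v(r)$ into $s^{-5}\mathsf v(sr)$ and $\Per(E)$ into $s^{-5}\Per(E)$. So $\sum_{k\ge0}\mathsf v(s\lambda^k)^2\lesssim\Per(E)^2$ for every $s>0$. Integrate over $s\in[s_0,\lambda s_0]$ against $\mathrm ds/s$ and let $s_0\to0$. This gives $\int_0^\infty\mathsf v(r)^2\ud r/r\lesssim\Per(E)^2$, which is the theorem with $t=r^2$.
\end{proof}

\subsubsection{Derivatives tangent to a vertical hyperplane}\label{sec:kernel}
The next lemma is the only step that has no analogue in the $3$-dimensional Heisenberg group. We write $(K\star u)(x)=\int_\HH K(h)u(xh)\ud h$.

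\begin{lem}\label{lem:kernel}
There is a universal constant $\kappa\ge1$ with the following property. For every unit vector $\nu\in\R^4$ and every $r>0$, there are $U\in\cU$, vectors $v_1,v_2,v_3\in\nu^\perp$ with $|v_i|\lesssim1$, and functions $K_1,K_2,K_3:\HH\to\mathbb C$ supported in $B_{\kappa r}$, such that
\begin{equation}\label{eq:rep}
T_r^Uf=r\sum_{i=1}^3K_i\star\nabla_{v_i}f\qquad\text{for every smooth }f,
\end{equation}
and
\begin{equation}\label{eq:holder}
\|K_i\|_1\lesssim1,\qquad\|K_i(\cdot\,h)-K_i\|_1\lesssim\sqrt{N(h)/r}\qquad\text{for every }h\in\HH.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: the identity for $\nu=X_1$ and $r=1$.} Take $U=X_1$ and $(v_1,v_2,v_3)=(Y_1,X_2,Y_2)$. On the subgroup $W=W_{X_1}$, with coordinates $y_1,x_2,y_2,z$, we have
\[
\nabla_{Y_1}=\partial_{y_1},\qquad\nabla_{X_2}=\partial_{x_2}-\tfrac12y_2\partial_z,\qquad\nabla_{Y_2}=\partial_{y_2}+\tfrac12x_2\partial_z .
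\]
Therefore every $u\in C_c^\infty(W)$ satisfies
\[
\partial_zu=\nabla_{X_2}\nabla_{Y_2}u-\nabla_{Y_2}\nabla_{X_2}u,\quad\partial_{x_2}u=\nabla_{X_2}u+\tfrac12\partial_z(y_2u),\quad\partial_{y_2}u=\nabla_{Y_2}u-\tfrac12\partial_z(x_2u).
\]
A function in $C_c^\infty(W)$ with integral zero is the Euclidean divergence of a smooth compactly supported field. By the last two displays, it is also of the form $\sum_i\nabla_{v_i}u_i$ with $u_i\in C_c^\infty(W)$.

For a function $u$ on $W$ let $u^{(s)}=s^{-5}u\circ\delta_{1/s}$, which has the same $L_1(W)$ norm as $u$. Fix $\sigma\in C_c^\infty(W)$ with integral $1$, and choose $\xi_i,\psi_i\in C_c^\infty(W)$ such that
\[
\sigma(\cdot\,Z^{-1})-\sigma=-\sum_i\nabla_{v_i}\xi_i,\qquad\sigma^{(1/2)}-\sigma=-\sum_i\nabla_{v_i}\psi_i.
\]
By scaling, $\sigma^{(s/2)}-\sigma^{(s)}=-s\sum_i\nabla_{v_i}\psi_i^{(s)}$. In what follows, sums over $s$ run through $1,\frac12,\frac14,\dots$. If $\varphi$ is smooth on $W$, then $\int\sigma^{(s)}\varphi\to\varphi(\0)$ as $s\to0$. Telescoping and integrating by parts, we get
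\[
\varphi(\0)=\int_W\sigma\varphi+\sum_i\sum_ss\int_W\psi_i^{(s)}\nabla_{v_i}\varphi.
\]
Subtract this from the same identity for $\varphi(\cdot\,Z)$. The result is
\begin{equation}\label{eq:ki}
\varphi(Z)-\varphi(\0)=\sum_i\int_Wk_i\nabla_{v_i}\varphi,\qquad\text{where}\quad k_i=\xi_i+\sum_ss\big(\psi_i^{(s)}(\cdot\,Z^{-1})-\psi_i^{(s)}\big).
\end{equation}
Each $k_i$ is integrable and compactly supported. Let $\chi(a)=e^{\ii\pi a}\1_{[0,1]}(a)$. The map $(a,w)\mapsto X_1^aw$ is a measure-preserving bijection from $\R\times W$ to $\HH$, and we define
\[
K_i(X_1^aw)=\chi(a)k_i(w).
\]
Apply~\eqref{eq:ki} to $\varphi(w)=f(xX_1^aw)$, multiply by $\chi(a)$ and integrate over $a$. This gives~\eqref{eq:rep}.

\smallskip
\emph{Step 2: regularity of the kernels.} Let $\psi$ be one of the functions $\xi_i,\psi_i$, let $0<s\le1$, and put $\Phi(X_1^aw)=\chi(a)\psi^{(s)}(w)$. We claim that
\begin{equation}\label{eq:Phi}
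\|\Phi(\cdot\,h)-\Phi\|_1\lesssim N(h)/s .
\end{equation}
The left side is subadditive in $h$. Every $h$ is a product of eight elements $V^b$ with $V\in\cU$ and $|b|\lesssim N(h)$: four that match its first four coordinates, and four that form a commutator. So we may assume that $h=V^b$.

If $V\ne X_1$, then $h\in W$, and the left side of~\eqref{eq:Phi} is at most $|b|\,\|\nabla_V\psi^{(s)}\|_1\lesssim|b|/s$. If $V=X_1$, then~\eqref{eq:comm} gives $X_1^awX_1^b=X_1^{a+b}wZ^{-by_1}$, where $y_1$ is the coordinate of $w$. The left side is then at most
\[
\|\chi(\cdot+b)-\chi\|_1\|\psi\|_1+|b|\,\|y_1\partial_z\psi^{(s)}\|_1\lesssim|b|+|b|/s.
\]
This proves~\eqref{eq:Phi}. The left side of~\eqref{eq:Phi} is also $O(1)$, and it does not change if $\Phi$ is translated by the central element $Z$. Summing over the terms of $k_i$, we obtain
\[
\|K_i(\cdot\,h)-K_i\|_1\lesssim\sum_s\min\{s,N(h)\}\le\sum_s\sqrt{sN(h)}\lesssim\sqrt{N(h)}.
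\]

\smallskip
\emph{Step 3: general $\nu$ and $r$.} Choose $U\in\cU$ to maximize $|\langle U,\nu\rangle|$. We need a linear map $M$ of $\R^4$ that preserves $\omega$, has norm $O(1)$, sends $X_1$ to $U$, and sends $Y_1,X_2,Y_2$ into $\nu^\perp$. Swapping the indices $1$ and $2$, and the rotation $(X_1,Y_1)\mapsto(Y_1,-X_1)$, are orthogonal maps that preserve $\omega$. By composing with them, we may assume that $U=X_1$. Then $\nu^\perp=\{x_1=ay_1+bx_2+cy_2\}$ with $|a|,|b|,|c|\le1$, and we can take
\[
MX_1=X_1,\quad MX_2=X_2+bX_1,\quad MY_2=Y_2+cX_1,\quad MY_1=Y_1+aX_1+cX_2-bY_2.
\]

Since $M$ preserves $\omega$, it has determinant $1$ and $\|M^{-1}\|\lesssim1$. Thus $\theta(p,z)=(rMp,r^2z)$ is an automorphism of $\HH$ with Jacobian $r^6$, and $N(\theta h)\asymp rN(h)$. Moreover,
\[
T_1^{X_1}(f\circ\theta)=(T_r^Uf)\circ\theta,\qquad\nabla_v(f\circ\theta)=r(\nabla_{Mv}f)\circ\theta.
\]
Applying Step~1 to $f\circ\theta$ proves the lemma with the vectors $Mv_i$ and the kernels $r^{-6}K_i\circ\theta^{-1}$.
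\end{proof}

\subsubsection{Averaging the gradient}\label{sec:jensen}
Set $\lambda=\kappa+5$, and let $f$ be smooth with $\|\nabla f\|_1<\infty$. Define
\[
Q_ju(x)=\fint_{B_{\lambda^j}}u(xh)\ud h,\qquad G_0=\nabla f,\qquad G_j=Q_jG_{j-1},\qquad m_j=\|G_j\|_1=\int_\HH|G_j|.
\]
The averages act on each of the four coordinates. The fields $G_j$ need not be gradients, and we will not need them to be. By Jensen's inequality, $m_0\ge m_1\ge\dots\ge0$.

Fix $k\ge0$ and put $r=\lambda^k$. For $g\in\HH$, let $\nu_g=G_{k+1}(g)/|G_{k+1}(g)|$, or $\nu_g=X_1$ if $G_{k+1}(g)=0$. Let $\Pi_g$ be the orthogonal projection of $\R^4$ onto $\nu_g^\perp$. For $0\le j\le k$, put
\[
\alpha_j(g)=\fint_{gB_{(\kappa+3)r}}|\Pi_gG_j(x)|\ud x.
\]

\begin{lem}\label{lem:jensen}
For $0\le j\le k$ we have $\int_\HH\alpha_j(g)\ud g\lesssim\sqrt{m_0(m_j-m_{k+1})}$.
\end{lem}

\begin{proof}
Let $\mu$ be the law of the product $h_{k+1}h_k\cdots h_{j+1}$, where the $h_i$ are independent and $h_i$ is uniform on $B_{\lambda^i}$. Then $G_{k+1}(g)=\int G_j(gh)\ud\mu(h)$. The function $S(g)=\int|G_j(gh)|\ud\mu(h)$ has integral $m_j$.

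We always have $N(h_k\cdots h_{j+1})\le2r$. Conditioning on this factor shows that $\mu$ has density $1/|B_{\lambda r}|$ on $B_{(\lambda-2)r}=B_{(\kappa+3)r}$. Every $v\in\R^4$ satisfies
\[
|\Pi_gv|^2=|v|^2-\langle v,\nu_g\rangle^2\le2|v|\big(|v|-\langle v,\nu_g\rangle\big),
\]
and $\int\langle G_j(gh),\nu_g\rangle\ud\mu(h)=|G_{k+1}(g)|$. Hence, by Cauchy--Schwarz,
\[
\alpha_j(g)\lesssim\int|\Pi_gG_j(gh)|\ud\mu(h)\le\sqrt{2S(g)\big(S(g)-|G_{k+1}(g)|\big)}.
\]
Integrating over $g$ and using Cauchy--Schwarz again gives the bound $\sqrt{2m_j(m_j-m_{k+1})}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Keep $k$ fixed, and fix $g\in\HH$ as well. Apply Lemma~\ref{lem:kernel} with $\nu=\nu_g$ and $r=\lambda^k$, and let $(K,v)$ be one of the three pairs $(K_i,v_i)$. The functions $u_j=\langle v,G_j\rangle$ satisfy $u_0=\nabla_vf$ and $u_{j+1}=Q_{j+1}u_j$. Since $v\perp\nu_g$, they also satisfy $|u_j|\lesssim|\Pi_gG_j|$. We telescope and move each averaging operator onto the kernel:
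\[
K\star\nabla_vf=K\star u_k+\sum_{j=0}^{k-1}K\star(u_j-Q_{j+1}u_j)=\sum_{j=0}^kL_j\star u_j,
\]
where
\[
L_k=K,\qquad L_j=\fint_{B_{\lambda^{j+1}}}\big(K-K(\cdot\,h^{-1})\big)\ud h\quad(0\le j<k).
\]
Each $L_j$ is supported in $B_{(\kappa+1)r}$, and $\|L_j\|_1\lesssim\lambda^{(j-k)/2}$ by~\eqref{eq:holder}. Therefore
\[
\fint_{gB_{2r}}|L_j\star u_j|\le\frac{\|L_j\|_1}{|B_{2r}|}\int_{gB_{(\kappa+3)r}}|u_j|\lesssim\lambda^{(j-k)/2}\alpha_j(g).
\]
Together with~\eqref{eq:rep}, this shows that
\[
\frac1r\min_{U\in\cU}\fint_{gB_{2r}}|T_r^Uf|\lesssim\sum_{j=0}^k\lambda^{(j-k)/2}\alpha_j(g).
\]
Now integrate over $g$. By Lemma~\ref{lem:jensen} and Cauchy--Schwarz,
\[
\beta_{\lambda^k}(f)^2\lesssim\bigg(\sum_{j=0}^k\lambda^{(j-k)/2}\sqrt{m_0(m_j-m_{k+1})}\bigg)^2\lesssim m_0\sum_{j=0}^k\lambda^{(j-k)/2}(m_j-m_{k+1}).
\]
Finally, sum over $k$ and write $\ell=k-j$. For each $\ell$ the sum over $j$ telescopes, so
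\[
\sum_{k=0}^\infty\beta_{\lambda^k}(f)^2\lesssim m_0\sum_{\ell=0}^\infty\lambda^{-\ell/2}\sum_{j=0}^\infty(m_j-m_{j+\ell+1})\le m_0^2\sum_{\ell=0}^\infty(\ell+1)\lambda^{-\ell/2}\lesssim\|\nabla f\|_1^2.\qedhere
\]
\end{proof}

This completes the proofs of Theorems~\ref{thm:cont}, \ref{thm:iso}, \ref{thm:embed} and~\ref{thm:gap}.

\subsection{Earlier work and remaining questions}\label{sec:history}
The Heisenberg group entered the study of Sparsest Cut through the work of Lee and Naor~\cite{LN06}. Cheeger and Kleiner gave two proofs that it has no bi-Lipschitz embedding into $L_1$. The first~\cite{CK10a} uses the structure of sets of finite perimeter~\cite{FSS01}, and the second~\cite{CK10b} classifies the sets that are monotone along horizontal lines. Cheeger, Kleiner and Naor~\cite{CKN11} made this quantitative. Vertical-versus-horizontal inequalities were then proved for $L_2$ by Austin, Naor and Tessera~\cite{ANT13}, and for $L_p$ with $p>1$ by Lafforgue and Naor~\cite{LN14}.

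The closest earlier work is that of Naor and Young~\cite{NY17,NY18}, which to our knowledge contains the only previous proof of Theorem~\ref{thm:gap}. They prove the isoperimetric inequality for intrinsic Lipschitz graphs by slicing and applying the $L_2$ inequality of~\cite{ANT13}. They then reduce general sets to Ahlfors-regular ones. For these they construct a corona decomposition in the manner of David and Semmes~\cite{DS93}, using the stability of monotone sets. That decomposition is a structural theorem in its own right, and our argument does not recover it.

\subsubsection{Sources of the ingredients}
The route from isoperimetry to non-embeddability follows~\cite{LN14,NY17}; we have only made the instance explicit. The use of monotonicity along lines comes from~\cite{CK10b}. Sorting gaps by length, so that the total failure of monotonicity is bounded by the perimeter, comes from~\cite{CKN11}.

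Lemma~\ref{lem:kernel} rests on the fact that a vertical hyperplane of $\HH$ contains a copy of the $3$-dimensional Heisenberg group. The same fact underlies the slicing argument of Naor and Young, and the earlier height estimate of Monti and Vittone~\cite{MV15} for perimeter minimizers.

The quantity $S-|G_{k+1}|$ in Lemma~\ref{lem:jensen} is a version of De Giorgi's excess. Charging errors to the increments of the $L_1$ norm of a vector-valued martingale is a technique from the study of endpoint Sobolev inequalities. See Ayoush, Stolyarov and Wojciechowski~\cite{ASW21}, who build on Janson~\cite{Jan77}, and Stolyarov~\cite{Sto20}. The contribution of the present paper is Proposition~\ref{prop:main}, together with the observation that it combines with the one-dimensional Lemma~\ref{lem:lines} to give the sharp inequality.

\subsubsection{Dimension three}
In the $3$-dimensional Heisenberg group a vertical plane has only one horizontal direction, so Step~1 of Lemma~\ref{lem:kernel} is unavailable. This is unavoidable: Naor and Young~\cite{NY22} showed that the optimal exponent in that group is $4$ rather than $2$. We do not know whether averaging the gradient can also replace the foliated corona decompositions in their proof.

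\subsubsection{Uniform demands}
When all demands are equal, the integrality gap is $O(\sqrt{\log n})$ by the theorem of Arora, Rao and Vazirani~\cite{ARV09}. Our instances have nonuniform demands and say nothing about this case. A recent preprint~\cite{OAI26} uses a different construction to obtain the lower bound $\Omega(\sqrt{\log n}/(\log\log n)^3)$ for uniform demands, along a sequence of values of $n$. It would be interesting to know whether the iterated logarithm can be removed.

\end{document}
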